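\documentclass[10pt,a4paper]{amsart}
\usepackage[margin=30mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\newtheorem{maincorollary}[maintheorem]{Corollary}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cL}{\mathcal L}
\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}
\newcommand{\fn}{\mathfrak n}
\newcommand{\fd}{\mathfrak d}
\newcommand{\fl}{\mathfrak l}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fm}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
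\newcommand{\ac}{\mathrm{ac}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ch}{char}
\DeclareMathOperator{\SL}{SL}

\title[The main conjecture at inert primes]{The Iwasawa main conjecture for elliptic curves over CM extensions at inert primes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $E$ be a modular elliptic curve over a totally real field $F$ of degree $d$, let $K/F$ be a CM extension, and let $p\ge7$ be a good ordinary prime unramified in $K$. We prove the Iwasawa main conjecture for $E$ over the $\Z_p^{d+1}$-extension of $K$ without requiring the primes above $p$ to split in $K/F$. We assume that $E/K$ has root number $+1$, together with explicit local and big-image hypotheses. After a quadratic base change, Wan's theorem bounds only a product of two Selmer groups. The new ingredient is a way to isolate one factor. We construct large groups of tame characters of order $p$ whose nontrivial members remove the zeros of the other factor from a given disc, while changing the first factor by an arbitrarily small amount.
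\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $F$ be a totally real field of degree $d$ with different $\fd_F$, and let $E/F$ be a modular elliptic curve of conductor $\fn$. Let $K/F$ be a totally imaginary quadratic extension with discriminant $\fd_{K/F}$. Let $p\ge7$ be a prime, and suppose that $E$ has good ordinary reduction at the primes above $p$. Write $K_\infty$ for the compositum of the cyclotomic $\Z_p$-extension and the anticyclotomic $\Z_p^d$-extension of $K$. Put $\Gamma:=\Gal(K_\infty/K)$ and $\Lambda:=\Z_p[[\Gamma]]$.

The algebraic object of the main conjecture is the Pontryagin dual $X(E/K_\infty)$ of $\Sel_{p^\infty}(E/K_\infty)$. The analytic object is the $(d+1)$-variable $p$-adic $L$-function $\cL_p(E/K)\in\Lambda[1/p]$, which interpolates the values $L(E/K,\psi,1)$ at the finite order characters $\psi$ of $\Gamma$. The conjecture asserts that $\cL_p(E/K)$ generates the characteristic ideal of $X(E/K_\infty)$.

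For $F=\Q$, this is proved under various hypotheses by Skinner--Urban \cite{SU}, using Kato's work, and by Burungale--Castella--Skinner \cite[Theorem 1.4.1]{BCS}. For general $F$, Wan \cite{Wan} proved one divisibility, and equality follows on combining it with anticyclotomic Euler systems (see \cite{VO1} and \cite[Theorem A.2]{VO2}). These results rest on Eisenstein congruences on unitary groups, and they all assume that
\begin{equation}\tag{spl}\label{spl}
\text{every prime of $F$ above $p$ splits in $K$.}
\end{equation}
Neither side of the conjecture needs \eqref{spl} for its definition. When \eqref{spl} fails, the earlier results known to us concern only the anticyclotomic directions \cite{BD,Longo,VO1,Wang,Xie} or, for fields abelian over $\Q$, the cyclotomic one.

We remove \eqref{spl}. Write $\fn=\fn^+\fn^-$, where the primes of $\fn^+$ split in $K$ and those of $\fn^-$ do not. Our hypotheses are the following.
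\begin{itemize}[leftmargin=4em]
\item[(disc)] The ideals $(p)$, $\fn$, $\fd_F$, $\fd_{K/F}$ are pairwise coprime, and $\fd_{K/F}$ has a prime factor $v_0\nmid2$.
\item[(def)] The ideal $\fn^-$ is squarefree, and its number of prime factors is congruent to $d$ modulo $2$.
\item[(ord)] $a_v(E)\not\equiv0,\pm1\pmod p$ for every $v\mid p$.
\item[(im)] The image of $G_F$ in $\mathrm{Aut}(E[p])$ contains $\SL_2(\F_p)$.
\item[(min)] If $\ord_v(j_E)<0$, then $p\nmid\ord_v(j_E)$. If $E$ has additive reduction at $v$, then $\mathrm Nv\not\equiv-1\pmod p$.
\end{itemize}
For a fixed curve without complex multiplication, (im) and (min) exclude finitely many $p$. Under (def) the root number of $E/K$ is $+1$, and we normalize $\cL_p(E/K)$ by the Gross period (Section \ref{sec:ac}).

\begin{maintheorem}[The main conjecture]\label{A}
Assume \textup{(disc)}, \textup{(def)}, \textup{(ord)}, \textup{(im)} and \textup{(min)}. Each prime of $F$ above $p$ may be split or inert in $K$. Then:
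\begin{enumerate}[label=\rm(\arabic*)]
\item The module $X(E/K_\infty)$ is $\Lambda$-torsion.
\item We have $\cL_p(E/K)\in\Lambda$ and $\ch_\Lambda X(E/K_\infty)=(\cL_p(E/K))$.
\end{enumerate}
\end{maintheorem}

The characters in the next statement need not be anticyclotomic.

\begin{maincorollary}\label{B}
Under the same hypotheses, let $\psi$ be a finite order character of $\Gamma$. Then $L(E/K,\psi,1)\ne0$ if and only if the Bloch--Kato Selmer group $H^1_f(K,V_pE\otimes\psi)$ vanishes.
\end{maincorollary}

Over abelian fields we can also treat root number $-1$.

\begin{maintheorem}\label{C}
Suppose that $E$ is defined over $\Q$ and that $K/\Q$ is abelian. Assume \textup{(disc)}, \textup{(ord)}, \textup{(im)}, \textup{(min)}, and that $\fn^-$ is squarefree. Then $X(E/K_\infty)$ is $\Lambda$-torsion, and $\ch_\Lambda X(E/K_\infty)=(\cL_p(E/K))$ in $\Lambda[1/p]$.
\end{maintheorem}

The proof of Theorem \ref{A} has three steps.
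\begin{enumerate}
\item \emph{Base change.} Following \cite{Wan,BCS}, we pass to a totally real quadratic extension $F_\eps/F$ over which Wan's theorem applies. This bounds the product of the Selmer groups of $E$ and of its twist $E':=E\otimes\eps$. At split primes, such factors can be separated by using three characters $\eps_1$, $\eps_2$, $\eps_1\eps_2$ (compare \cite[Section 1.5]{BCS}). That is impossible here: every usable $\eps$ takes the value $-1$ at the inert primes above $p$, so a product of two of them is never usable.
\item \emph{Separation.} This step is new. Fix a small disc in the character space of $\Gamma$. We construct arbitrarily large groups $\cX$ of characters $G_F\to\mu_p$ with two properties on this disc. For $\chi\in\cX$, the algebraic and analytic $L$-functions of $E\otimes\chi$ have as many zeros as those of $E$. For $1\ne\chi\in\cX$, the algebraic $L$-function of $E'\otimes\chi$ has none. Now apply Wan's theorem over the field cut out by $\eps$ and $\cX$. An excess zero of $\cL_p(E/K)$ is counted $\#\cX$ times, whereas the contribution of $E'$ stays bounded. Hence there is no excess zero.
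\item \emph{Anticyclotomic descent.} As in \cite{SU,VO1}, the opposite divisibility on a quotient of $\Lambda$ turns the resulting divisibility into an equality.
\end{enumerate}

We add two remarks.

(1) The use of transverse local conditions to shrink Selmer groups in cyclic extensions is due to Mazur--Rubin \cite{MR1,MR2}. Congruences among twists of $p$-power order are used to prove nonvanishing results in \cite{FKK,KN}, and higher differences on grids of twists are central to Smith's work \cite{Smith}. What we add is a choice of characters that shrinks the Selmer group of one curve while fixing the $L$-functions of another to any prescribed precision.

(2) We do not treat anomalous primes, or primes $p$ that ramify in $K$. Root number $-1$ is covered only in the setting of Theorem \ref{C}. The obstruction in general is the parity condition in Lemma \ref{lem:parity}.

\section{Setup}

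This section fixes the auxiliary twist and recalls the algebraic and analytic $L$-functions. The hypotheses of Theorem \ref{A} are in force until Section \ref{sec:odd}. We fix an isomorphism $\overline\Q_p\simeq\C$ and a primitive $p$-th root of unity $\zeta$, and we write $\eta$ for the quadratic character of $K/F$. Since $\SL_2(\F_p)$ is perfect, (im) persists over solvable extensions of $F$ and for quadratic twists of $E$.

\subsection{Iwasawa algebras}
For a CM field $M$, define $M_\infty$, $\Gamma_M$ and $\Lambda_M$ as for $K$, and let $\Psi_M:G_M\to\Lambda_M^\times$ be the tautological character. If $K\subseteq M$, then $K_\infty\subseteq M_\infty$, which gives a map $\Lambda_M\to\Lambda$. The characteristic ideal of a non-torsion module is taken to be zero. The symbol $\doteq$ means equality up to a unit, after inverting $p$ and enlarging the coefficient field.

Let $\cO$ be the ring of integers of a finite extension of $\Q_p(\zeta)$, with uniformizer $\varpi$, and put $S:=\cO[[z]]$. For nonzero $g\in S[1/p]$, let $\lambda(g)$ be the number of zeros of $g$ in the open unit disc, counted with multiplicity. By Weierstrass preparation,
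\begin{equation}\label{eq:lambda}
g\in S\smallsetminus p^NS,\quad g'\equiv g\pmod{p^NS}\quad\Longrightarrow\quad g'\ne0\ \text{ and }\ \lambda(g')=\lambda(g).
\end{equation}

\subsection{The auxiliary quadratic twist}

\begin{lemma}\label{lem:eps}
There is a totally even quadratic character $\eps$ of $G_F$ such that $\eps_v=\eta_v$ for all $v\mid p\fn\fd_F$, and whose conductor is a prime $\fl\nmid2p\fn\fd_F$ that splits in $K$.
\end{lemma}

\begin{proof}
Write $K=F(\sqrt\delta)$, and let $\Sigma$ be the set of primes dividing $2p\fn\fd_F\fd_{K/F}$. Choose a totally positive $a\in F^\times$ that lies in $\delta F_v^{\times2}$ for $v\mid p\fn\fd_F$, is a unit at $v_0$, and is a square at the other primes of $\Sigma$. The character $\eta_{v_0}$ is nontrivial on units, so we can arrange that $\prod_{v\in\Sigma}\eta_v(a)=1$. By Dirichlet's theorem for ray classes, we can also arrange that the part of $(a)$ outside $\Sigma$ is a prime $\fl$. The product formula gives $\eta(\fl)=1$. Take for $\eps$ the character of $F(\sqrt a)/F$.
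\end{proof}

We fix such an $\eps$, write $F_\eps$ for its field, and put $E':=E\otimes\eps$. This curve has conductor $\fn\fl^2$, and it is isomorphic to $E$ over $K_w$ for every $w\mid p\fn$.

\subsection{Selmer complexes}
Let $(M,B)$ be $(K,E')$ or $(M,E)$. In the second case, $M$ is a CM field abelian over $K$, unramified above $p\fn$, with residue degrees $1$ or $p$ above $p$. Let $R$ be a complete noetherian local $\Z_p$-algebra with finite residue field. Let $\kappa:G_M\to1+\fm_R$ be a character unramified outside $p$ and a finite set $Q$ of primes of $F$ not dividing $p\fn\fl$. Put $T:=T_pB\otimes R(\kappa)$.

We write $C_Q(M,B,\kappa)$ for the Selmer complex \cite{Nek} of $T$ with the ordinary condition $\Fil^+T$ above $p$, no condition above $Q$, and the unramified condition elsewhere. We omit $Q$ when it is exactly the set of primes outside $p$ above which $\kappa$ ramifies.

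\begin{proposition}\label{prop:complex}
The following statements hold.
\begin{enumerate}[label=\rm(\arabic*)]
\item The complex $C_Q(M,B,\kappa)$ is represented by $[R^n\to R^n]$ in degrees $1$ and $2$, and its formation commutes with base change in $R$. Its determinant $\cA_Q(M,B,\kappa)\in R$ generates the Fitting ideal of its $H^2$, and so is well defined up to a unit.
\item Its $H^1$ injects into $H^1(M,T)$.
\item The element $\cA(M,B,\Psi_M)$ generates $\ch_{\Lambda_M}X(B/M_\infty)$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $w\nmid p$. By the first part of (min), $(T_pB)^{I_w}$ is a direct summand of $T_pB$ whose formation commutes with $\otimes R$. Hence the complex is perfect and commutes with base change. Over the residue field, $H^0$ and, by duality, $H^3$ vanish, because $B[p]^{G_M}=0$. The Euler characteristic is zero by Tate's formulas. This proves (1).

By (ord), $H^0(M_w,T/\Fil^+T)=0$ for $w\mid p$, which gives (2). Duality identifies $H^2$ with the dual of the strict Greenberg Selmer group over $M_\infty$, and this is the classical Selmer group; see \cite[Section 9.6]{Nek}. This gives (3).
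\end{proof}

The two conventions for the action of $\Gamma_M$ on a Pontryagin dual differ by $\gamma\mapsto\gamma^{-1}$. By the functional equation, this involution preserves the ideals generated by the untwisted $p$-adic $L$-functions, so the choice does not matter.

\subsection{$p$-adic $L$-functions with tame level}
Let $B$ be $E$ or a quadratic twist of $E$ unramified above $p$. For $w\mid p$, let $\alpha_w$ be the unit root of $B/K_w$. For a finite order character $\xi$ of $G_K$ with Gauss sum $\tau(\xi)$, put
\[
L^*(B/K,\xi):=\tau(\xi)\prod_{w\mid p}e_w(\xi)\cdot L(B/K,\xi^{-1},1).
\]
Here $e_w(\xi)=\alpha_w^{-n}$ if $\xi$ has conductor exponent $n>0$ at $w$, and $e_w(\xi)=(1-\alpha_w^{-1}\xi(w))(1-\alpha_w^{-1}\xi(w)^{-1})$ otherwise. For a finite set $Q$ of primes of $F$ prime to $p\fd_F\fd_{K/F}$ and to the conductor of $B$, let $\mathcal G_Q$ be the ray class group of $K$ modulo $p^\infty\prod_{q\in Q}q$.

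\begin{proposition}\label{prop:measure}
There is a period $\Omega_B\in\C^\times$, independent of $Q$, and there are elements $\Theta_{B,Q}\in\Z_p[[\mathcal G_Q]]$, such that for every finite order character $\xi$ of $\mathcal G_Q$,
\[
\xi(\Theta_{B,Q})=\prod_w\bigl(a_w(B)-\xi(w)-\xi(w)^{-1}\bigr)\cdot\frac{L^*(B/K,\xi)}{\Omega_B}.
\]
The product runs over the primes $w$ of $K$ above $Q$ at which $\xi$ is unramified.
\end{proposition}

\begin{proof}
This is the modular symbol construction over the number field $K$ \cite{Haran}; see also \cite{Deppe}, and \cite{MT} for the model case of $\Q$. We recall why one period serves for all $Q$. By (im), the base change to $K$ of the newform of $B$ is cuspidal. It defines a compactly supported cohomology class of degree $d$ on a locally symmetric space whose level is the conductor of $B/K$. By multiplicity one and the rationality of the Hecke eigenvalues, a multiple of this class is integral.

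For each modulus $\fm$, the coefficients of the Mazur--Tate element of modulus $\fm$ are integrals of this class over Borel--Moore cycles on that same space. They are therefore integers. The displayed factors are those of the norm relations at $w\nmid\fm$. Stabilization at $p$ involves only the units $\alpha_w$.
\end{proof}

Let $\chi:G_F\to\mu_p$ be ramified exactly at such a set $Q$. We denote by $\cL(B,\chi)\in\Lambda[\zeta]$ the image of $\Theta_{B,Q}$ under $g\mapsto\chi(g)\Psi_K(g)$. The function $\cL_p(E/K)$ is a nonzero constant multiple of $\cL(E,1)$.

\subsection{The anticyclotomic divisibility}\label{sec:ac}
Fix a prime $\fp\mid p$ of $F$. Let $K_\infty^\ac\subset K_\infty$ be the anticyclotomic $\Z_p^{[F_\fp:\Q_p]}$-extension unramified outside $\fp$. Let $\Lambda^\ac$ be its Iwasawa algebra, and write $g\mapsto g^\ac$ for the projection $\Lambda\to\Lambda^\ac$.

For $B\in\{E,E'\}$, let $\theta_B\in\Lambda^\ac$ be Hung's theta element \cite{Hung}. Its square interpolates the values $L(B/K,\psi,1)$ divided by the Gross period. The multipliers $e_w$ for $w\nmid\fp$ define units of $\Lambda^\ac$ by (ord), so the two interpolation formulas give
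\begin{equation}\label{eq:ac}
\cL(B,1)^\ac=c_B\,u_B\,\theta_B^2,\qquad c_B\in\Q_p^\times,\quad u_B\in(\Lambda^\ac)^\times.
\end{equation}
The normalization by the Gross period is $\cL_p(E/K):=c_E^{-1}\cL(E,1)$.

\begin{theorem}[Wang, Hung]\label{thm:ac}
For $B\in\{E,E'\}$, the element $\theta_B$ is not divisible by $p$, and $\cA(K,B,\Psi_K)^\ac$ divides $\theta_B^2$ in $\Lambda^\ac$.
\end{theorem}

\begin{proof}
As in Proposition \ref{prop:complex}(3), the element $\cA(K,B,\Psi_K)^\ac$ generates the characteristic ideal of the dual Selmer group of $B$ over $K^\ac_\infty$. Unramified classes away from $p$ are locally trivial here, since $B[p^\infty]^{I_w}$ is divisible and $V_pB$ has no $G_{K_w}$-invariants.

The assertions are then \cite[Theorem B]{Hung} and \cite[Theorem 1]{Wang}, which allow $\fp$ to be inert; see also \cite[Corollary 1]{Wang}. Wang's hypotheses (ST) and (PO) follow from (def) and (ord). His hypotheses $(\mathrm{CR}^+)$ and $(\fn^+\text{-DT})$ follow from $p\ge7$, from (im), and from the fact that $B[p]$ has the same conductor as $B$. The remaining assumption in \cite{Wang} is Ihara's lemma for Shimura curves. Under (im) it is a theorem of Manning--Shotton \cite{MS}; see \cite{Xie} for a proof that avoids it.
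\end{proof}

In particular, $\cL(E,1)$, $\cA(K,E,\Psi_K)$ and $\cA(K,E',\Psi_K)$ are nonzero.

\section{Twists by characters of order $p$}\label{sec:twists}

Here we construct the characters used in the separation step. Fix a continuous homomorphism $\varphi:\Lambda\to S$ with $\varphi(\gamma)\equiv1\pmod\varpi$ for all $\gamma\in\Gamma$. Extend it $\cO$-linearly, and put $\kappa:=\varphi\circ\Psi_K$. For each $N$, the image of $\cO[[\Gamma]]$ in $S/p^NS$ is finite. In particular, there is a finite subextension $K_1$ of $K_\infty/K$, Galois over $F$, such that $\kappa\equiv1\pmod p$ on $G_{K_1}$.

\subsection{Auxiliary primes}
Put $W_1:=E'[p]$ and $W_2:=E'[p]\otimes\eta$. These $G_F$-modules are absolutely irreducible on $G_K$, and so they are not isomorphic. Let $\mathcal V\subset F^\times/F^{\times p}$ be the finite group of classes whose valuations are all divisible by $p$. Put $H:=K_1(\mu_p,\mathcal V^{1/p})$.

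\begin{definition}
A prime $q\nmid p\fn\fl\fd_F\fd_{K/F}$ of $F$ is \emph{auxiliary} if it splits completely in $H$, if $\eps(q)=-1$, and if $\Frob_q$ acts on $E'[p]$ as a nontrivial unipotent element.
\end{definition}

Let $q$ be auxiliary. We record three properties.
\begin{enumerate}[label=(Q\arabic*)]
\item\label{Q1} There is a character $\chi_q:G_F\to\mu_p$ ramified exactly at $q$. Indeed, a character of order $p$ of $(\cO_F/q)^\times$ is trivial on $\mathcal V$, and so it extends by class field theory.
\item\label{Q2} The only eigenvalue of $\Frob_q$ on $E[p]$ is $-1$. Hence $a_q(E)\equiv-2\pmod p$, and $H^i(F_q,E[p])=0$ for all $i$.
\item For $W\in\{W_1,W_2\}$, the space $H^1(F_q,W)$ is a hyperbolic plane for the local Tate pairing, which is symmetric. One isotropic line is the unramified subspace. We call the other one the \emph{transverse} line.
\end{enumerate}
An identification $W/(\Frob_q-1)W\simeq\F_p$ determines linear forms $f_q,\partial_q$ on $H^1(F_q,W)$ as follows. The form $f_q$ kills the transverse line and is evaluation at $\Frob_q$ on the unramified line. The form $\partial_q$ kills the unramified line and is scaled so that
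\[
\langle c,c'\rangle_q=f_q(c)\partial_q(c')+\partial_q(c)f_q(c').
\]

\begin{lemma}\label{lem:cheb}
For $j=1,2$, let $V_j\subset H^1(F,W_j)$ be a finite-dimensional subspace with a linear form $\ell_j$. There are infinitely many auxiliary primes $q$ at which $V_1$ and $V_2$ are unramified and for which, with suitable identifications, $f_q|_{V_j}=\ell_j$ for both $j$.
\end{lemma}

\begin{proof}
The extension $H/F$ is solvable and unramified at $\fl$. Hence $\eps$ is nontrivial on $G_H$, and $G_{HF_\eps}$ acts on $E'[p]$ through all of $\SL_2(\F_p)$. We can thus choose $\sigma\in G_H$ with $\eps(\sigma)=-1$ that acts on $E'[p]$ as a nontrivial unipotent element. Fix identifications $W_j/(\sigma-1)W_j\simeq\F_p$.

Put $H':=HF_\eps(E'[p])$. The element $-1\in\Gal(H'/HF_\eps)$ is central in $\Gal(H'/F)$, so $H^1(H'/F,W_j)=0$. It follows that the evaluation map
\[
G_{H'}\longrightarrow\Hom(V_1,W_1)\oplus\Hom(V_2,W_2)
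\]
is surjective. Otherwise, by Schur's lemma, some nonzero class in $V_1$ or $V_2$ would vanish on $G_{H'}$. Choose $g\in G_{H'}$ such that $c(g\sigma)=c(g)+c(\sigma)$ has image $\ell_j(c)$ in $W_j/(\sigma-1)W_j$, for all $c\in V_j$ and both $j$. Now apply Chebotarev's theorem to $g\sigma$.
\end{proof}

\subsection{Blocks of primes with trivial Selmer group}
For $W\in\{W_1,W_2\}$, let $\Sel(W)\subset H^1(F,W)$ be defined by the ordinary condition above $p$ and the unramified condition elsewhere. These conditions are self-dual. For a finite set $Q$ of auxiliary primes, define $\Sel^Q(W)$ by dropping the conditions at $Q$. Let $\Sel_Q(W)\subset\Sel^Q(W)$ consist of the classes that are transverse at every $q\in Q$.

\begin{lemma}\label{lem:parity}
We have $\dim\Sel(W_1)\equiv\dim\Sel(W_2)\pmod2$.
\end{lemma}

\begin{proof}
By (ord) and (min), the curves $E'$ and $E'\otimes\eta$ are non-anomalous above $p$, and their Tamagawa numbers are prime to $p$. So the two groups are their classical $p$-Selmer groups over $F$. Neither curve has a rational point of order $p$. By the Cassels--Tate pairing, the sum of the dimensions therefore has the parity of the corank of $\Sel_{p^\infty}(E'/K)$. The root number of $E'/K$ is $(-1)^d\eta(\fn\fl^2)=1$. Hence this corank is even, by the parity theorem of Nekov\'a\v r (see \cite[Theorem 3]{Wang}).
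\end{proof}

Later we will have no control over which auxiliary primes get used, apart from a parity. We therefore need the following strong form of the Selmer-shrinking argument.

\begin{proposition}\label{prop:blocks}
For every $r\ge1$, there are disjoint nonempty finite sets $Q_1,\dots,Q_r$ of auxiliary primes with the following property. If $I\subseteq\{1,\dots,r\}$ has odd cardinality and $Q_I:=\bigcup_{i\in I}Q_i$, then
\[
\Sel_{Q_I}(W_1)=\Sel_{Q_I}(W_2)=0.
\]
\end{proposition}

\begin{proof}
By Lemma \ref{lem:parity}, we can choose $n\ge1$ such that $n-\dim\Sel(W_j)$ is even and nonnegative for both $j$. We shall take $Q_i=\{q_{i,1},\dots,q_{i,n}\}$. We describe the requirements coming from one module $W$. Lemma \ref{lem:cheb} allows us to meet them for both modules at once.

Put $h:=\dim\Sel(W)$. Choose a basis $x_1,\dots,x_h$ of the dual of $\Sel(W)$, and put $x_t:=0$ for $h<t\le n$.

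\smallskip\noindent\underline{Step 1: A model alternating form.}
Write a vector $y\in(\F_p^n)^r$ as $y=(u_i,v_i)_{i\le r}$, with $u_i\in\F_p^h$ and $v_i\in\F_p^{n-h}$. Let $Z$ be the subspace on which $\sum_iu_i=0$, and let $Z_I\subseteq Z$ consist of the vectors supported on $I$. Let $J$ be a nondegenerate alternating form on $\F_p^{n-h}$. Define a bilinear form on $\F_p^h$ by
\[
P(u,u'):=\sum_{1\le t\le h/2}u^{(2t-1)}u'^{(2t)}+\begin{cases}u^{(h)}u'^{(h)}&\text{if $h$ is odd,}\\0&\text{if $h$ is even.}\end{cases}
\]
Put
\[
m(y,y'):=\sum_iJ(v_i,v_i')+\sum_{i<k}\bigl(P(u_i,u_k')-P(u_i',u_k)\bigr).
\]
We claim that this alternating form is nondegenerate on $Z_I$ when $\#I$ is odd.

Let $y$ lie in the radical. Then all $v_i$ vanish, and the linear form $\sum_{i<k}P(u_i,\cdot)-\sum_{i>k}P(\cdot,u_i)$ is independent of $k\in I$. For consecutive elements $i<k$ of $I$, this says that
\[
P(u_i,\cdot)+P(\cdot,u_k)=0.
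\]
Thus $u_i^{(2t-1)}=0$ and $u_k^{(2t)}=0$ for $t\le h/2$. Each of these coordinates therefore vanishes at all indices of $I$ but one, and it vanishes at the last index because $\sum u_i=0$. If $h$ is odd, we also get $u_k^{(h)}=-u_i^{(h)}$. Since $\#I$ is odd and $\sum u_i=0$, this coordinate vanishes too. The claim follows.

\smallskip\noindent\underline{Step 2: Realizing the model.}
For a finite set $Q$ of auxiliary primes, put $\partial:=(\partial_q)_{q\in Q}$. By Poitou--Tate duality,
\begin{equation}\label{eq:PT}
\partial(\Sel^Q(W))=\Bigl\{y\in\F_p^Q:\ \sum_qy_qf_q=0\text{ on }\Sel(W)\Bigr\}.
\end{equation}
By global reciprocity, the form
\[
\beta(c,c'):=\sum_{q\in Q}f_q(c)\partial_q(c')
\]
on $\Sel^Q(W)$ is alternating. Its values do not change when $Q$ is enlarged. We choose the primes $q_{i,t}$ in lexicographic order, so that the set $Q$ of primes chosen so far always satisfies:
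\begin{enumerate}[label=(\alph*)]
\item $f_{q_{i,t}}=x_t$ on $\Sel(W)$, for every $q_{i,t}\in Q$;
\item $\beta(c,c')=m(\partial c,\partial c')$ for all $c,c'\in\Sel^Q(W)$.
\end{enumerate}
Given (a), the space \eqref{eq:PT} consists of the vectors of $Z$ supported on $Q$.

Let $(i,t)$ be the next index. We specify a linear form $\ell$ on $\Sel^Q(W)$, and we use Lemma \ref{lem:cheb} to choose $q=q_{i,t}\notin Q$ with $f_q=\ell$ on that space.

If $i=1$ and $t\le h$, let $\ell$ be any extension of $x_t$. Then (a) persists. By \eqref{eq:PT}, the relaxed Selmer group does not grow, so (b) persists as well.

Otherwise, there is a vector $y^0\in Z$ supported on $Q$ and the new index, with coordinate $1$ at the new index. Put
\[
\ell(c):=m(\partial c,y^0)-\sum_{q'\in Q}f_{q'}(c)\,y^0_{q'}.
\]
Since $y^0\in Z$, the form $\ell$ restricts to $x_t$ on $\Sel(W)$, which gives (a). By \eqref{eq:PT}, we have $\Sel^{Q\cup\{q\}}(W)=\Sel^Q(W)\oplus\F_pc^0$ for some $c^0$ with $\partial c^0=y^0$. The definition of $\ell$ says that $\beta(c,c^0)=m(\partial c,y^0)$ for $c\in\Sel^Q(W)$. Both forms are alternating, so (b) follows.

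\smallskip\noindent\underline{Step 3: Conclusion.}
Let $\#I$ be odd, and let $c\in\Sel_{Q_I}(W)$. Then $\beta(c,c')=0$ for all $c'\in\Sel^{Q_I}(W)$. By (b) and \eqref{eq:PT}, the vector $\partial c$ lies in the radical of $m$ on $Z_I$. So $\partial c=0$, that is, $c\in\Sel(W)$. For $i\in I$ and all $t$, we then have $x_t(c)=f_{q_{i,t}}(c)=0$. Hence $c=0$.
\end{proof}

\begin{proposition}\label{prop:nozero}
Let $\chi:G_F\to\mu_p$ be ramified exactly at a set $Q$ of auxiliary primes with $\Sel_Q(W_1)=\Sel_Q(W_2)=0$. Then $\cA(K,E',\kappa\chi)\in S$ has no zero in the open unit disc.
\end{proposition}

\begin{proof}
Suppose that it vanishes at $z_0$. Let $\cO'$ be the ring of integers of a finite extension of $\cO[1/p]$ containing $z_0$, and let $k$ be its residue field. Let $T$ be the specialization of $T_pE'\otimes S(\kappa\chi)$ at $z_0$, over $\cO'$.

The specialized matrix in Proposition \ref{prop:complex}(1) has a primitive vector in its kernel. By Proposition \ref{prop:complex}(2), we obtain a class $c\in H^1(K,T)$ with nonzero reduction $\bar c\in H^1(K,E'[p])\otimes k$. The class $\bar c$ is ordinary above $p$ and unramified outside $p$ and $Q$.

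Let $w$ lie above $q\in Q$, so that $K_w=F_q$. We show that $\bar c$ is transverse at $w$. Choose a generator $t$ of tame inertia with $\chi(t)=\zeta$, and a Frobenius lift $\Phi$ with $\chi(\Phi)=1$. Then $t$ acts on $T$ by $\zeta$. Since $q$ splits completely in $K_1$, there is a basis $e_1,e_2$ of $T_pE'$ such that
\[
\Phi e_1\equiv e_1,\qquad\Phi e_2\equiv e_1+e_2\pmod{pT}.
\]
The space $T[1/p]$ has no local cohomology at $w$, so $H^1(K_w,T)\simeq H^0(K_w,T[1/p]/T)$. By the displayed congruences, this module is generated by $e_1/(\zeta-1)$. The corresponding cocycle sends $t$ to $e_1$, and it sends $\Phi$ into $p(\zeta-1)^{-1}T$. Its reduction is therefore the class $(\log_\zeta\chi)\,e_1\in H^1(F_q,E'[p])$. This class is ramified. It is also isotropic, because it takes values in a Galois-stable line. So it spans the transverse line.

Finally, $H^1(K,E'[p])=H^1(F,W_1)\oplus H^1(F,W_2)$, and all our local conditions are stable under $\Gal(K/F)$. Thus $\bar c\in(\Sel_Q(W_1)\oplus\Sel_Q(W_2))\otimes k=0$, a contradiction.
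\end{proof}

\subsection{A recurrence lemma}
A twist of order $p$ preserves an integral group ring element only modulo $\zeta-1$. When there are many independent characters to choose from, some twists preserve it to any given precision.

\begin{lemma}\label{lem:rec}
Let $\mathcal R$ be a finite $\Z[\zeta]$-module killed by $p^N$, and let $e\ge1$. There is an integer $r$ with the following property. For every function $u:\F_p^r\to\mathcal R$ of the form
\[
u(a)=\sum_{g\in\F_p^r}\zeta^{a\cdot g}\,b_g\qquad(b_g\in\mathcal R),
\]
there is a subspace of dimension $e$ on which $u$ is constant and in which every nonzero vector has an odd number of nonzero coordinates.
\end{lemma}

\begin{proof}
Expanding $\zeta^{a\cdot g}=\prod_i\bigl(1+(\zeta^{a_ig_i}-1)\bigr)$ gives
\[
u(a)=\sum_{I\subseteq\{1,\dots,r\}}c_I(a),\qquad c_I(a):=\sum_g\prod_{i\in I}(\zeta^{a_ig_i}-1)\,b_g.
\]
We have $c_\emptyset=u(0)$. Moreover, $c_I(a)=0$ if $a_i=0$ for some $i\in I$, or if $\#I\ge D:=N(p-1)$. Choose $k$ such that $p^N$ divides $\binom{p^k}{j}$ for $0<j<D$, and put $n:=(p^e-1)/(p-1)$.

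If $\#I=j<D$, list $I$ in increasing order and regard $c_I$ as a function $\F_p^j\to\mathcal R$. This colours the $j$-element sets, and the number of colours is independent of $r$ and $u$. By Ramsey's theorem, for large $r$ there is a set of $np^k$ indices on which the colour of $I$ depends only on $\#I$. Cut this set into $n$ consecutive intervals of length $p^k$.

Let $a$ be constant on each interval and zero elsewhere. The sets $I$ contained in the intervals and meeting them in $j_1,\dots,j_n$ points all have the same value $c_I(a)$. There are $\prod_t\binom{p^k}{j_t}$ such sets, and this number is divisible by $p^N$ when $0<\sum j_t<D$. Hence $u(a)=u(0)$.

Finally, let $l_1,\dots,l_n$ represent the nonzero linear forms on $\F_p^e$ up to scalars. Send $v\in\F_p^e$ to the vector that equals $l_t(v)$ on the $t$-th interval. For $v\ne0$, this vector has exactly $p^{e-1}p^k$ nonzero coordinates. The image is the required subspace.
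\end{proof}

\section{Base change and the divisibility over $K$}

\subsection{Wan's divisibility}
We quote \cite[Theorem 3]{Wan}, specialized from the Hida family to weight two as in the proof of \cite[Theorem 3.2.1]{BCS}. Conditions (H1)--(H3) are those of \cite[Hypothesis 3.1.1]{BCS}. We need the result only after inverting $p$, so no comparison of periods is involved.

\begin{theorem}[Wan]\label{thm:Wan}
Let $F'$ be a totally real field of even degree in which $p\ge7$ is unramified. Let $B/F'$ be a modular elliptic curve of conductor $\fm$, with good ordinary reduction above $p$. Let $M/F'$ be a CM extension, ramified at some finite prime, in which all primes dividing $p\fm\fd_{F'}$ split. Assume that $B[p]$ is absolutely irreducible over $M$, and that:
\begin{enumerate}[label=\rm(H\arabic*)]
\item $B[p]$ is absolutely irreducible over $F'(\mu_p)$;
\item $B[p]$ has a minimal modular lifting;
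\item if $B[p]$ is absolutely irreducible on $G_{F'_v}$ but not on $I_v$, then $\mathrm Nv\not\equiv-1\pmod p$.
\end{enumerate}
Then $\cL_p(B/M)$ divides $\ch_{\Lambda_M}X(B/M_\infty)$ after inverting $p$.
\end{theorem}

Here $\cL_p(B/M)$ is the $p$-adic $L$-function of \cite[Theorem 82]{Wan}. Up to $\doteq$, it interpolates a constant multiple of $L^*(B/M,\psi)$.

Let $\cX$ be a finite group of characters $G_F\to\mu_p$ ramified only at auxiliary primes. Let $F'$ be the field cut out by $\eps$ and $\cX$, and put $M:=KF'$. Theorem \ref{thm:Wan} applies to $E$ and $M/F'$, for the following reasons.
\begin{itemize}
\item The field $F'$ is totally real of even degree, and $p$ is unramified in it. The curve $E/F'$ is modular by solvable base change.
\item A prime dividing $p\fn\fd_{F'}$ lies above $p\fn\fd_F$, above $\fl$, or above an auxiliary prime. In the first case it splits in $M$ because $\eps_v=\eta_v$. In the other two cases the prime below it splits in $K$. The primes above $v_0$ ramify in $M$.
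\item The irreducibility conditions follow from (im).
\item The extension $F'/F$ is unramified at $\fn$. So by (min), $T_pE$ is itself a minimal lifting.
\item Suppose that $E[p]$ is as in (H3) at a prime $v'$ of $F'$ above $v$. Then $E$ has additive reduction at $v$, and $E[p]|_{G_{F_v}}$ is induced from the unramified quadratic extension. So the residue degree of $v'/v$ is odd, and hence is $1$ or $p$. Thus $\mathrm Nv'\equiv\mathrm Nv\not\equiv-1\pmod p$.
\end{itemize}

\subsection{Projection to $K$}
Keep $\cX$ and $M$ as above, and let $\varphi$ and $\kappa$ be as in Section \ref{sec:twists}. Write $\varphi_M$ for the composite $\Lambda_M\to\Lambda\to S$.

\begin{lemma}\label{lem:factor}
We have
\begin{align*}
\varphi_M(\cA(M,E,\Psi_M))&\doteq\prod_{\chi\in\cX}\cA(K,E,\kappa\chi)\,\cA(K,E',\kappa\chi),\\
\varphi_M(\cL_p(E/M))&\doteq\prod_{\chi\in\cX}\varphi(\cL(E,\chi))\,\varphi(\cL(E',\chi)).
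\end{align*}
The same formulas hold in $\Lambda[\zeta]$, before applying $\varphi$.
\end{lemma}

\begin{proof}
After inverting $p$, Shapiro's lemma decomposes $C(M,E,\kappa)$ according to the characters $\chi$ and $\eps\chi$ of $\Gal(M/K)$. Each summand has the unramified condition at all primes outside $p$. Where $\chi$ ramifies, the inertia invariants and the local cohomology of the summand vanish, so the unramified condition agrees with no condition. Taking Fitting ideals of $H^2$ gives the first formula.

For the second, evaluate at finite order characters $\psi$ of $\Gamma$ that ramify at every $w\mid p$. These are Zariski dense. The complex $L$-values factor by Artin formalism. The powers of the unit roots agree, because $M/K$ is unramified above $p$ and $\eps|_{G_K}$ is locally trivial there. Writing $\mathfrak c$ for conductors over $K$, we have
\[
\tau(\psi\chi)=\tau(\psi)\,\tau(\chi)\,\psi(\mathfrak c_\chi)\,\chi(\mathfrak c_\psi),\qquad\prod_{\chi\in\cX}\chi=1.
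\]
The residue degrees of $M/K$ above $p$ are odd. So the Hasse--Davenport relation gives $\tau(\psi|_{G_M})=\tau(\psi)^{[M:K]}\psi(\gamma)$ for a fixed $\gamma\in\Gamma$. Hence the two sides differ by a nonzero constant and a unit.
\end{proof}

Combining Theorem \ref{thm:Wan}, Proposition \ref{prop:complex}(3) and Lemma \ref{lem:factor}, we obtain
\begin{equation}\label{eq:product}
\prod_{\chi\in\cX}\varphi(\cL(E,\chi))\ \Big|\ \prod_{\chi\in\cX}\cA(K,E,\kappa\chi)\,\cA(K,E',\kappa\chi)\qquad\text{in }S[1/p].
\end{equation}

\subsection{Separating the two factors}
Abbreviate
\[
\cL:=\cL(E,1),\qquad\cA:=\cA(K,E,\Psi_K),\qquad\cA':=\cA(K,E',\Psi_K).
\]
These are nonzero elements of $\Lambda$ by Section \ref{sec:ac}.

\begin{theorem}\label{thm:div}
The element $\cL$ divides $\cA$ in $\Lambda[1/p]$.
\end{theorem}

\begin{proof}
Suppose not. We derive a contradiction in three steps.

\smallskip\noindent\underline{Step 1: The disc.}
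Identify $\Lambda$ with $\Z_p[[T_0,\dots,T_d]]$. Write $\cL/\cA=U/V$, with $U$ and $V$ coprime in $\Lambda[1/p]$ and $U$ not a unit. The ring $\Lambda[1/p]$ is Jacobson, and its residue fields are finite over $\Q_p$. So for a suitable $\cO$ there is a point $x\in(\varpi\cO)^{d+1}$ with $U(x)=0$ and $V(x)\ne0$.

Choose $c\in\Z_p^{d+1}$ such that $\cL\cA\cA'$ does not vanish identically on the line through $x$ with direction $c$. Define $\varphi(T_i):=x_i+p^bc_iz$ with $b\ge1$. For large $b$, the series $\varphi(\cA)$ has no zero in the open unit disc except possibly $z=0$. At $z=0$, the series $\varphi(\cL)$ vanishes to higher order than $\varphi(\cA)$. Thus
\begin{equation}\label{eq:excess}
\lambda(\varphi(\cL))\ge\lambda(\varphi(\cA))+1.
\end{equation}
Choose $e\ge1$ with $p^e>\lambda(\varphi(\cA'))$. Choose $N$ such that neither $\varphi(\cL)$ nor $\varphi(\cA)$ lies in $p^NS$.

\smallskip\noindent\underline{Step 2: The characters.}
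Let $\mathcal R_0$ be the image of $\cO[[\Gamma]]$ in $S/p^NS$, which is finite. Let $r$ be given by Lemma \ref{lem:rec} for $\mathcal R=\mathcal R_0^2$ and $e$. Take $Q_1,\dots,Q_r$ as in Proposition \ref{prop:blocks}, and let $Q$ be their union. Using \ref{Q1}, put
\[
\chi_i:=\prod_{q\in Q_i}\chi_q,\qquad\chi_a:=\prod_i\chi_i^{a_i}\quad(a\in\F_p^r).
\]
The character $\chi_a$ is ramified exactly at $Q_I$, where $I$ is the support of $a$.

Put $G:=\F_p^r$. The $\log_\zeta\chi_i$ define a homomorphism $G_K\to G$. Together with $\Psi_K$, it gives a character $\widetilde\Psi:G_K\to\Lambda[G]^\times$. Put
\[
\widetilde\cA:=\cA_Q(K,E,\widetilde\Psi),\qquad\widetilde\cL:=\widetilde\Psi(\Theta_{E,Q}).
\]
Let $\widetilde\cA_a,\widetilde\cL_a\in S$ be the images of these elements of $\Lambda[G]$ under $\varphi$ and $g\mapsto\zeta^{a\cdot g}$.

By \ref{Q2}, the local complexes of $E$ above $Q$ are acyclic, and so are the unramified local conditions there. Also by \ref{Q2}, the factors at $Q$ in Proposition \ref{prop:measure} reduce to $-4$ modulo the maximal ideal of $S$. Hence
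\[
\widetilde\cA_a\in S^\times\cdot\cA(K,E,\kappa\chi_a),\qquad\widetilde\cL_a\in S^\times\cdot\varphi(\cL(E,\chi_a)).
\]
Apply Lemma \ref{lem:rec} to the function $a\mapsto(\widetilde\cA_a,\widetilde\cL_a)\bmod p^N$. Let $\cX$ consist of the $\chi_a$ with $a$ in the resulting subspace, so that $\#\cX=p^e$.

\smallskip\noindent\underline{Step 3: Counting zeros.}
By \eqref{eq:lambda}, for every $\chi\in\cX$ the series $\cA(K,E,\kappa\chi)$ and $\varphi(\cL(E,\chi))$ are nonzero, and
\[
\lambda(\cA(K,E,\kappa\chi))=\lambda(\varphi(\cA)),\qquad\lambda(\varphi(\cL(E,\chi)))=\lambda(\varphi(\cL)).
\]
Every nontrivial $\chi\in\cX$ is ramified exactly at some $Q_I$ with $\#I$ odd. By Propositions \ref{prop:blocks} and \ref{prop:nozero}, the series $\cA(K,E',\kappa\chi)$ then has no zeros. So the right side of \eqref{eq:product} is nonzero, and counting zeros in \eqref{eq:product} gives
\[
p^e\lambda(\varphi(\cL))\le p^e\lambda(\varphi(\cA))+\lambda(\varphi(\cA')).
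\]
By \eqref{eq:excess}, this forces $p^e\le\lambda(\varphi(\cA'))$, contrary to the choice of $e$.
\end{proof}

\section{Applications to main conjectures}

\subsection{Root number $+1$}

\begin{proof}[Proof of Theorem \ref{A}]
Part (1) holds because $\cA\ne0$. Write $\cL=p^m\cL_0$ with $\cL_0\in\Lambda\smallsetminus p\Lambda$. Since $\Lambda$ is factorial, Theorem \ref{thm:div} gives $\cA=\cL_0h$ for some $h\in\Lambda$.

By \eqref{eq:ac}, we have $\cL_0^\ac=c\,u_E\,\theta_E^2$ with $c=p^{-m}c_E$. As $p\nmid\theta_E$, the constant $c$ lies in $\Z_p$. By Theorem \ref{thm:ac}, the element $\cA^\ac=c\,u_E\,\theta_E^2\,h^\ac$ divides $\theta_E^2$. So $c$ and $h^\ac$ are units. The map $\Lambda\to\Lambda^\ac$ is local, so $h$ is a unit. Therefore $\cL_p(E/K)=c^{-1}\cL_0$ lies in $\Lambda$ and generates $(\cA)=\ch_\Lambda X(E/K_\infty)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
The multipliers $e_w(\psi)$ are nonzero, and $L(E/K,\psi^{-1},1)$ is the complex conjugate of $L(E/K,\psi,1)$. By Theorem \ref{A}, we thus have $L(E/K,\psi,1)\ne0$ if and only if $\psi(\cA)\ne0$. By Proposition \ref{prop:complex}(1), this holds if and only if $H^1(C(K,E,\psi))[1/p]=0$. Since $E$ has good ordinary reduction above $p$, this group is $H^1_f(K,V_pE\otimes\psi)$.
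\end{proof}

\subsection{Arbitrary root number over abelian fields}\label{sec:odd}
Theorem \ref{A} has no splitting condition at $p$. So the argument with three quadratic characters, mentioned in the introduction, is now available.

\begin{proof}[Proof of Theorem \ref{C}]
Choose distinct rational primes $\ell_1,\ell_2\equiv1\pmod{8p\,\mathrm N(\fn)\,\mathrm{disc}(K)}$. Let $\eps_i$ be the character of $\Q(\sqrt{\ell_i})$. Put $E_0:=E$ and $E_i:=E\otimes\eps_i$ for $i=1,2$. Write $\cL_i:=\cL(E_i,1)$ and $\cA_i:=\cA(K,E_i,\Psi_K)$. Consider the three pairs
\[
(E_0,F(\sqrt{\ell_1})),\qquad(E_0,F(\sqrt{\ell_2})),\qquad(E_1,F(\sqrt{\ell_1\ell_2})).
\]
In each pair the curve has conductor $\fn$; for the third pair, note that $\eps_1$ becomes everywhere unramified. Each field has even degree, and the primes above $p\fn$ split in it. So $\fn^-$ acquires an even number of prime factors, and the other hypotheses are preserved. Theorem \ref{A} therefore applies to each pair, with the CM field obtained by adjoining $K$.

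Project the three equalities to $\Lambda$. The proof of Lemma \ref{lem:factor}, with $\cX$ trivial, applies to these quadratic extensions and gives
\[
\cL_0\cL_1\doteq\cA_0\cA_1,\qquad\cL_0\cL_2\doteq\cA_0\cA_2,\qquad\cL_1\cL_2\doteq\cA_1\cA_2.
\]
Since $K/\Q$ is abelian, Rohrlich's theorem \cite{Roh} shows that each $\cL_i$ is nonzero on the cyclotomic line. So all six elements are nonzero. Multiplying the first two relations and cancelling the third gives $\cL_0^2\doteq\cA_0^2$. Hence $\cL_0\doteq\cA_0$.
\end{proof}

\end{document}
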